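\documentclass{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\Qpb}{\overline{\mathbb Q}_p}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ft}{\mathfrak t}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Bounding periods of subvarieties under polarized endomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

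\begin{abstract}
For an endomorphism of $\bP^N$ of degree $d\ge2$ over a number field $K$, we bound the periods of all periodic subvarieties defined over $K$ in terms of $N$, $d$, $[K:\Q]$ and the number of primes of bad reduction. Nothing is assumed about the degree, the reduction or the rational points of the subvariety. We also show that every polarized endomorphism over a finitely generated field of characteristic $0$ has an iterate fixing all of its rational periodic subvarieties.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Phi$ be an endomorphism of $\bP^N$ of degree $d\ge 2$ over a number field $K$. The conjecture of Morton and Silverman \cite{MoSi} predicts a bound for the number of preperiodic points in $\bP^N(K)$ involving only $N$, $d$ and $[K:\Q]$. No such bound is known. The periods of rational points can, however, be bounded once the primes of bad reduction are taken into account \cite{MoSi,Fak1,Hutz0}.

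Bell, Ghioca and Tucker \cite{BGT1,BGT2} took up the problem of extending these bounds from points to subvarieties. (Subvarieties are always closed and geometrically irreducible.) Here even the existence of a bound for a single map is unclear. Northcott's theorem does not apply, because periodic subvarieties can have arbitrarily large degree, as the graphs of the iterates of $f$ do under $(f,f)$. We obtain such bounds for all endomorphisms of projective space of degree at least $2$.

\begin{theorem}\label{global}
Given $N,D\ge1$, $d\ge2$ and $s\ge0$, there is a constant $C(N,d,D,s)$ with the following property. Let $K$ be a number field of degree at most $D$, and let $\Phi$ be an endomorphism of $\bP^N_K$ of degree $d$ with at most $s$ primes of bad reduction. Then every periodic subvariety defined over $K$ has period at most $C(N,d,D,s)$.
\end{theorem}

Recall that an endomorphism $\Phi$ of a projective variety is \emph{polarized} if $\Phi^*L\cong L^{\otimes d}$ for some ample $L$ and some $d\ge2$.

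\begin{theorem}\label{polarized}
Let $\Phi$ be a polarized endomorphism of a projective variety $X$ over a finitely generated field $K$ of characteristic $0$. There is an integer $b\ge1$ such that:
\begin{enumerate}
\item $\Phi^b(Y)=Y$ for every periodic subvariety $Y\subset X$ defined over $K$;
\item for every $x\in X(K)$ and every closed $V\subset X_{\overline K}$, the set $\{n:\Phi^n(x)\in V\}$ is a union of arithmetic progressions of common difference $b$ and a set of Banach density zero.
\end{enumerate}
\end{theorem}

Part (2) says that one modulus serves for all instances of the dynamical Mordell--Lang problem for $\Phi$ over $K$. Both theorems follow by applying the next result at two primes.

\begin{theorem}\label{local}
Let $N\ge1$ and $d\ge2$, and let $q$ be a power of a prime $p\nmid d$. There is an integer $b=b(N,d,q)$ with the following property. Let $K$ be a finite extension of $\Q_p$ with residue field $\mathbb F_q$, and let $\Phi$ be an endomorphism of $\bP^N_K$ of degree $d$ with good reduction. Then the period of every periodic subvariety defined over $K$ divides $bp^e$ for some $e\ge0$.
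\end{theorem}

Earlier bounds restrict either the map or the subvariety. The paper \cite{BGT1} treats \'etale maps and \cite{BGT2} treats split maps of $(\bP^1)^n$; both need a suitable rational point on the subvariety. Hutz \cite{Hutz1} allows any endomorphism of $\bP^N$, but requires the subvariety and its iterates to have good reduction. For non-special split maps there are also bounds over $\C$, due to Ghioca and Nguyen \cite{GN} for polynomials and to Pakovich \cite{Pak2} for rational functions. The results on split maps rest on the classification of invariant subvarieties in \cite{MeSc,Pak1}. Periodic curves of regular polynomial endomorphisms are studied in \cite{Xie,Zhong}. Unlike \cite{BGT1,BGT2}, we do not bound the exponent $e$ over a single local field. Our constants are not effective.

To prove Theorem~\ref{local} we find, on a periodic subvariety $V$, a generic point which is $p$-adically recurrent and has bounded residue degree. The obstacle is ramification: all points of small residue degree might fall into superattracting cycles. We show that a cover of $V$ of bounded degree is fibered over a variety which either has bounded degree or is a torsor under $\mathbb G_m$ or an abelian variety. We then choose a recurrent fiber and argue by induction.

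Several tools are adapted from earlier work. The orbifold in Section~\ref{primitive} is a higher-dimensional version of the one Pakovich attaches to a generalized Latt\`es map (see \cite{Pak1}). Proposition~\ref{group} combines the length--area method of Briend and Duval \cite{BD} with the argument of Franks and Gromov for expanding maps \cite{Gromov}; see \cite{MYY,JSX} for related work on endomorphisms coming from groups. Proposition~\ref{deck} is an analogue of Levin's finiteness theorem \cite{Levin}. Lemma~\ref{variational} is a geometric form of Yuan's variational argument \cite{Yuan}, and its use was suggested by Yamanoi's work on truncated counting functions \cite{Yam}.

Section~\ref{useful} collects facts on families of subvarieties and on $p$-adic limits of iterates. Section~\ref{primitive} studies dynamical systems with no invariant fibration, and Section~\ref{curves} studies generic curves in them. The three theorems are proved in Section~\ref{proofs}.

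\section{Useful results}\label{useful}

Let $\Omega$ be a field isomorphic to $\C$, and let $k_0\subset\Omega$ be countable and algebraically closed. Subvarieties are taken over $\Omega$, and $k_0(V)$ is the field of definition of $V$. Two objects are \emph{conjugate} if an element of $\Aut(\Omega/k_0)$ takes one to the other. The \emph{locus} of a point over an algebraically closed subfield is the smallest subvariety defined over that subfield which contains it. The locus of a subvariety means that of its Chow point. A point of $V$ is \emph{generic over} $k_1\supset k_0$ if its locus over $\overline{k_1(V)}$ is $V$; when $k_1=k_0$ we just say \emph{generic}.

A \emph{system of weight} $d\ge2$ is a projective variety $P$ over $k_0$ with an endomorphism $\Phi$ and a very ample $L$ such that $\Phi^*L\cong L^{\otimes d}$. We use the same letters $\Phi$ and $L$ for all systems. Following \cite{MeSc}, we call a subvariety, or a finite tuple of subvarieties, \emph{skew-periodic} if it is conjugate to its image under some iterate of $\Phi$.

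For a normal projective variety $V$ of dimension $r\ge1$ with an ample class $L$, put
\[
|D|=(D\cdot L^{r-1})/L^r,\qquad \kappa(V)=|-K_V|.
\]
If $V$ is not normal, these refer to its normalization. If $g:V\to V'$ is finite and surjective, with ramification divisor $R_g$, and $g^*L'\equiv dL$, then
\begin{equation}\label{RH}
|g^*D|=d\,|D|,\qquad |R_g|=d\,\kappa(V')-\kappa(V),\qquad \deg g=d^rL^r/L'^r .
\end{equation}
In particular $\kappa(V)\ge0$ if $d>1$ and $(V',L')$ is conjugate to $(V,L)$.

The first lemma combines a construction from \cite{NZ} with a case of the canonical base property \cite{PZ}.

\begin{lemma}\label{chow}
Let $V$ be a subvariety of dimension $s$ of a system of weight $d$, and assume that $\Phi(V)$ is conjugate to $V$. Let $\cC_V$ be the normalization of the locus of $V$ over $k_0$, and let $V_c$ be the cycle attached to $c\in\cC_V$.
\begin{enumerate}
\item $\cC_V$ is a system of weight $d$, with $\Phi_*V_c=d^sV_{\Phi(c)}$ for all $c$.
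\item If $x$ is a generic point of $V$, then $V$ is defined over $\overline{k_0(x)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{RH}, the formula defines a dominant rational self-map of $\cC_V$. The formula persists on the closure of its graph, which is therefore finite over both factors. So the map is a finite morphism. On a curve in $\cC_V$, the degree of the ample Chow bundle $H$ is the degree of $L^{s+1}$ on the total space of the family. Hence $d^s\Phi^*H\equiv d^{s+1}H$, and numerical equivalence can be improved to linear equivalence by \cite[Lemma~2.3]{NZ}.

(2) Let $Y$ and $I$ be the loci over $k_0$ of $x$ and of $(x,V)$. Both are systems of weight $d$. The map $\Phi|_Y$ is \'etale at $x$, and $\Phi(V)$ is smooth at $\Phi(x)$. So $V$ is the only component of $Y\cap\Phi^{-1}(\Phi(V))$ through $x$, and $k_0(x,V)=k_0(x,\Phi(V))$. Thus
\[
d^{\dim I}=[k_0(x,V):k_0(\Phi(x),\Phi(V))]\le[k_0(x):k_0(\Phi(x))]=d^{\dim Y}.\qedhere
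\]
\end{proof}

For a generic point $x\in V$, let $V_A(x)$ be the closure of the union of $x$ and all irreducible rational curves in $V$ through $x$ of $L$-degree at most $A$. The next lemma is the argument used to bound Fano manifolds \cite[Chapter~V]{Kol}.

\begin{lemma}\label{rational}
Let $V$ be projective of dimension $r$, with $L$ ample.
\begin{enumerate}
\item If $\kappa(V)>0$, then $\dim V_A(x)>0$ for $A=2r/\kappa(V)$.
\item If $\dim V_A(x)=\dim V_{2A}(x)=s$, then $V_A(x)$ is irreducible, it is the fiber through $x$ of a rational fibration of $V$, and its degree is at most $A^s$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), apply the theorem of Miyaoka and Mori \cite[II.5.8]{Kol} to a general complete intersection curve in the normalization.

For (2), let $W$ be a component of $V_A(x)$ of dimension $s>0$, and let $y\in W$ be generic over $k_0(V,x)$. Then $y$ is generic in $V$. On a resolution, rational curves through generic points are free, and a chain of two free curves can be smoothed with one point fixed \cite[II.3.11, II.7.6]{Kol}. Hence $V_A(y)\subset V_{2A}(x)$. Each component of $V_A(y)$ contains $y$. As $y$ varies in $W$, it sweeps out a subvariety of $V_{2A}(x)$ containing $W$, which must be $W$. So $V_A(y)=W$, and $y\mapsto V_A(y)$ is the required fibration. Two generic points of $W$ lie on an irreducible curve in $W$ of degree at most $A$, so $\deg W\le A^s$ by \cite[V.2.9]{Kol}.
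\end{proof}

For the rest of this section, $\Omega=\Qpb$. Fix a nonprincipal ultrafilter $\fu$ on $\N$ which is idempotent for addition; it contains $a\N$ for every $a\ge 1$. For a point $y$ of a system, put
\[
\eps(y)=\lim_{j\to\fu}\Phi^j(y).
\]
The limit exists because the orbit is defined over a finite extension of $\Q_p$, and $\eps\circ\eps=\eps$. Replacing $(\Phi,\fu)$ by $(\Phi^a,\fu/a)$ does not change $\eps$. So by Lemma~\ref{chow}, every skew-periodic $V$ has a limit cycle $\eps(V)$, defined over any finite extension of $\Q_p$ over which $V$ and $\Phi$ are defined. Points and subvarieties fixed by $\eps$ are called \emph{recurrent}. Periodic subvarieties are recurrent.

Part (2) of the next lemma adapts an argument of Amerik \cite{Am}.

\begin{lemma}\label{padic}
Let $K$ and $\Phi$ be as in Theorem~\ref{local}.
\begin{enumerate}
\item The map $\eps$ is continuous on $\bP^N(K)$. There is $b=b(N,q)$ such that $\Phi^{bp^e}(x)\to x$ as $e\to\infty$, for every recurrent $x\in\bP^N(K)$.
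\item Let $X\subset\bP^N_K$ be a subvariety of dimension $s$. Assume that the cycles $d^{-sj}\Phi^j_*X$ have integer coefficients and converge to $X$ along $\fu$. Then, for any countable field $k_1$, there is a recurrent point of $X$, generic over $k_1$, whose degree over $K$ is bounded in terms of $N$, $d$, $q$ and $\deg X$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Since $\Phi$ is $1$-Lipschitz, so is $\eps$. The reduction $\bar x$ of a recurrent point is periodic. Its return map acts on the completed local ring $R=\fo_K[[t_1,\dots,t_N]]$, with maximal ideal $\fm$. Choose $b$ so that $\Phi^b$ fixes $\bar x$ and has only the eigenvalues $0$ and $1$ on $\fm/\fm^2$. On each finite $p$-group $R/\fm^i$, the map $\Phi^b$ is then the direct sum of a nilpotent map and a unipotent map. So its $p^e$-th powers converge to its unique idempotent power, which is also the limit along $\fu$.

(2) The reduction $\bar X$ of $X$ is periodic. The return map of a geometric component has degree a power of $d$, so it is generically \'etale. By Hrushovski's theorem, in the form \cite[Corollary~2]{Am}, every dense open subset of this component contains a periodic orbit. Hence there is a periodic smooth point $\bar x$ of $\bar X_{\rm red}$ at which the return map of $\bar X_{\rm red}$ is \'etale. There are finitely many possibilities for the reductions of $\Phi$ and $X$, so after an unramified extension of bounded degree, $\bar x$ is rational.

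As in (1), $\eps$ induces an endomorphism $\eps^*$ of $R$. It induces the identity on the completed local ring of $\bar X_{\rm red}$, where it is an idempotent automorphism. Number the affine coordinates so that $t_1,\dots,t_s$ are local parameters on $\bar X_{\rm red}$. Let $A$ be the completed local ring at $\bar x$ of the closure of $X$ over $\fo_K$. The map
\[
\fo_K[[\theta_1,\dots,\theta_s]]\longrightarrow A,\qquad\theta_l\longmapsto\eps^*t_l,
\]
is finite, and it is injective because $\dim A=s+1$. Its generic rank is at most the multiplicity of $\bar X$ at $\bar x$, hence at most $\deg X$. Choose values of the $\theta_l$ in the maximal ideal of $\fo_K$ at which $A$ has this rank. By Baire's theorem we may take them algebraically independent over a countable field containing $k_1$ over which $X$ and the $t_l$ are defined. We obtain $x\in X$, of degree at most $\deg X$, with $t_l(\eps(x))=\theta_l$. Then $\eps(x)\in X$ is the required point.
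\end{proof}

\section{The case of primitive varieties}\label{primitive}

Let $Z$ be a subvariety of dimension $m\ge1$ of a system of weight $d$, and let $z$ be a generic point of $Z$. Suppose that $\sigma\in\Aut(\Omega/k_0)$ satisfies $\sigma(Z,z)=\Phi(Z,z)$. In this section and the next we assume that $Z$ is \emph{primitive}: there is no subvariety $W\subset Z$, containing a generic point of $Z$, such that $0<\dim W<m$ and $(Z,W)$ is skew-periodic.

Put $k=\overline{k_0(Z)}$ and $F=k(z)$. Then $\sigma k=k$, and $\sigma F$ has index $d^m$ in $F$. By considering the locus of $z$ over $\overline\Lambda$, we get:
\begin{itemize}
\item[(P)] If $k\subsetneq\Lambda\subset\overline F$ and $\sigma^b\Lambda\subset\Lambda$ for some $b\ge1$, then $\Lambda$ has transcendence degree $m$ over $k$. In particular, for $u\in\overline F\setminus k$ and $b\geq 1$, the elements $u,\sigma^bu,\dots,\sigma^{(m-1)b}u$ are algebraically independent over $k$.
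\end{itemize}

For a finite extension $E/F$, let $Z_E$ be the normalization of $Z$ in $E$. Call $E$ \emph{invariant} if $\sigma E\subset E$. In that case $\sigma$ induces a finite self-map $g$ of the scheme $Z_E$, semilinear over $k$, with $g^*L\cong L^{\otimes d}$. Ramification always means ramification along prime divisors of these varieties.

A prime divisor $D$ is \emph{totally invariant} if $g^{b*}D=d^bD$ for some $b\ge1$. A finite set of prime divisors which is closed under taking preimages is permuted by $g$, so by \eqref{RH} its members are totally invariant. Consequently:
\begin{itemize}
\item[(D1)] If an effective divisor $D$ has a component which is not totally invariant, then the divisors $g^{j*}D$, $j\ge0$, are linearly independent.
\end{itemize}
A prime divisor is \emph{free} if it is not the image under any $g^n$, $n\ge1$, of a component of $R_g$. The pull-back of a free divisor is reduced and has free components. The divisors which are not free make up finitely many forward orbits, so the set $\mathcal P$ of preperiodic ones among them is finite. Moreover:
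\begin{itemize}
\item[(D2)] For each $D$ and all large $n$, every component of $g^{n*}D$ is free or lies in $\mathcal P$.
\end{itemize}

For a prime divisor $D$ on $Z_F$, let $\nu(D)$ be the greatest common divisor of the multiplicities of the free components of all the $g^{n*}D$, $n\ge0$. Put $\nu(D)=0$ if there are no such components. If $g$ has ramification index $e$ along $D$, then
\begin{equation}\label{divides}
\nu(g(D))\ \text{ divides }\ e\,\nu(D).
\end{equation}
Only finitely many $D$ have $\nu(D)\ne1$. Indeed, if $\Delta$ is a reduced sum of such divisors, then (D2) gives $(d^n-1)\kappa(Z)=|R_{g^n}|\ge\frac12d^n|\Delta|-O(1)$, so $|\Delta|\le2\kappa(Z)$.

Call a finite extension of $F$ \emph{admissible} if its ramification indices over each $D$ divide $\nu(D)$. Let $F^{\rm ad}$ be the union of the admissible extensions, and put
\[
\Gamma={\rm Gal}(F^{\rm ad}/F).
\]
By \eqref{divides} and Abhyankar's lemma, if $E$ is admissible then so is its pull-back $\sigma(E)F$. On the other hand, if a Galois extension is not admissible, then one of its pull-backs is ramified over a free divisor. Hence:
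\begin{itemize}
\item[(D3)] If $E/F$ is Galois and not admissible, the degree of the reduced branch divisor of $\sigma^n(E)F/F$ tends to infinity with $n$.
\end{itemize}

The function $\nu$ is determined by the sequence $(\sigma^{-j}Z)_{j\ge0}$. So it is defined over $k_0(c)$, where $c\in\cC:=\cC_Z$ is the point corresponding to $\sigma^{-n_0}Z$ for some $n_0\ge0$. Note that $\sigma c=\Phi(c)$.

\begin{proposition}\label{group}
Assume that $\Gamma$ is infinite. For a suitable $a$, the compositum $E$ of all admissible extensions of degree at most $a$ has the following property. Either $Z_E$ is isomorphic to an abelian variety defined over $k_0$, or $Z_E\cong\bP^1$ and $\{0,\infty\}$ is the preimage of $\{\nu=0\}$.
\end{proposition}

\begin{proof}
\textbf{Step (i).} Identify $\Omega$ with $\C$. Spread out $(Z_F,\nu)$ to a topologically locally trivial family $(Z_t,\nu_t)$ over a smooth dense open subset $\cC^\circ\subset\cC$, in such a way that the maps $Z_t\to Z_{\Phi(t)}$ satisfy \eqref{divides}.

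However we shrink $\cC^\circ$, it contains a repelling periodic orbit. Indeed, if $l=\dim\cC>0$, then $\Phi^n$ has $(1+o(1))d^{nl}$ repelling fixed points in $\cC^\circ$ \cite{Guedj,DNT}. By B\'ezout's theorem, only $O(nd^{n(l-1)})$ of its fixed points have an orbit meeting a given hypersurface. Fix a point $t_0$ of such an orbit, and let $f$ be the return map of $Z_{t_0}$, of weight $d_1$ say.

Let $U$ be the complement of $\{\nu\ne1\}$ in the smooth locus of $Z_{t_0}$. Let $\Pi$ be the quotient of $\pi_1(U)$ by the $\nu(D)$-th powers of the meridians of the divisors $D$. Then $\Gamma$ is the profinite completion of $\Pi$. By \eqref{divides}, the homomorphism $\pi_1(U\cap f^{-n}U)\to\Pi$ induced by $f^n$ factors through $\pi_1(U)$.

\textbf{Step (ii).} We show that $\Pi$ has polynomial growth. Let $\omega$ be a Fubini--Study form for a multiple of $L$, and put $\rho_n(x)=\sum_{f^n(y)=x}\|(Df^n_y)^{-1}\|$. The sum of the squares of the terms has integral $O(\int\omega\wedge f^{n*}\omega^{m-1})=O(d_1^{(m-1)n})$. By the Cauchy--Schwarz inequality,
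\[
\int\rho_n\,\omega^m=O(d_1^{mn-n/2}).
\]
Choose a finite symmetric set of loops generating $\pi_1(U)$. Move a small ball $B$ along each of them by an isotopy which returns to the identity. This gives generating loops $\gamma_{i,x}$ based at each $x\in B$. For almost all $x$ they avoid the branch loci of all the $f^n$. By Fubini's theorem, the total length of the $d_1^{mn}$ lifts of $\gamma_{i,x}$ by $f^n$ is $O(d_1^{mn-n/2})$ on average over $x$.

By \cite{Guedj}, the normalized pull-backs of a smooth probability measure converge to a measure giving no mass to proper subvarieties. So there is a compact set $U_0\subset U$ such that, for every large $n$, some $x\in B$ satisfies the above length bound and has at least half of $f^{-n}(x)$ in $U_0$. Choose $\delta>0$ so that loops of length at most $2\delta$ based in $U_0$ are contractible in $U$. For a small constant $\delta'>0$, every word of length at most $\delta'd_1^{n/2}$ in the $\gamma_{i,x}$ has a lift of length at most $\delta$ starting in $U_0$. If two words have such lifts with the same endpoints, they are equal in $\Pi$, by Step (i). Thus the ball of radius $\delta'd_1^{n/2}$ in $\Pi$ has at most $d_1^{2mn}$ elements.

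\textbf{Step (iii).} By Gromov's theorem \cite{Gromov}, $\Pi$ is virtually nilpotent. As it is infinite, for a suitable $a$ the field $E$ has a $\widehat\Z$-extension inside $F^{\rm ad}$. Note that $E/F$ is finite, Galois and invariant. Let $S\subset Z_E$ be the preimage of $\{\nu=0\}$. Then $g^{-1}(S)\subset S$ by \eqref{divides}, so the components of $S$ are totally invariant. Outside $S$ the inertia groups are finite, so the $\widehat\Z$-extension is unramified there. Hence the smooth locus of $Z_E\setminus S$ has positive first Betti number. Therefore either it carries a nonconstant unit $u$, or a resolution of $Z_E$ has a nontrivial Albanese variety.

In the first case $\sigma^bu\in k^*u^{d^b}$ for some $b\geq 1$, so $m=1$ by (P). If $\gamma$ is the genus of $Z_E$, the Riemann--Hurwitz formula for $g$ gives $2\gamma-2+\#S\le0$. So $\gamma=0$ and $\#S=2$.

In the second case, (P) shows that the Albanese map is generically finite onto its image. After shrinking $\cC^\circ$, the same holds for the corresponding cover $Z_{E,t_0}$ of $Z_{t_0}$, to which $f$ lifts. A non-uniruled normal projective variety with a polarized endomorphism is finitely covered by an abelian variety $A$ \cite[Theorem~1.21]{GKP}. The composite of this cover with the Albanese map is an isogeny onto its image, so $Z_{E,t_0}$ is a quotient of $A$ by translations. Since $\cC^\circ$ may be shrunk at will, $Z_E$ is an abelian variety.

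Finally, let $b$ be the period of $t_0$, and let $\pi$ be a local period map at $t_0$ for the polarized family $Z_{E,t}$. The isogenies $Z_{E,t}\to Z_{E,\Phi^b(t)}$ respect the polarizations up to a scalar. So $\pi\circ\Phi^b=\beta\circ\pi$ for a rational symplectic similitude $\beta$, which by countability may be taken independent of $t$. Now $\beta$ is an isometry of Siegel space fixing $\pi(t_0)$, whereas $t_0$ is repelling. So $\pi$ is constant, and $Z_E$ can be defined over $k_0$.
\end{proof}

Assume now that $\Gamma$ is finite. The fields $\sigma^n(F^{\rm ad})F$ decrease, so they stabilize at a field $M$ with $\sigma(M)F=M$. Put $M_j=\sigma^jM$ for $j\in\Z$, and $M_{-\infty}=\bigcup_jM_j$.

\begin{lemma}\label{M}
\begin{enumerate}
\item For $s\ge0$, the fields $M_1$ and $\sigma^{-s}F$ are linearly disjoint over $\sigma F$, with compositum $M_{-s}$.
\item If $E/M$ is finite and $\sigma^b(E)M=E$ for some $b\ge1$, then $E=M$.
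\item The finite extensions of $M$ which are ramified only over totally invariant divisors all lie in a single field $M_{-n}$. In particular $\Cl(Z_M)$ is finitely generated.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from $\sigma(M)F=M$ by comparing degrees.

In (2) we have $\sigma^b(E)F=E$. Again by degrees, $\sigma^bE$ and $F$ are linearly disjoint over $\sigma^bF$, so the Galois closure of $E/F$ satisfies the same equation. By (D3), $E$ is admissible. Then $E=\sigma^{bn}(E)F\subset M$ for large $n$.

For (3), a totally invariant divisor of $Z_M$ lies over a totally invariant divisor of $Z_F$, since the two have the same ramification index under a common return map. The latter divisor has $\nu=0$. So the extensions in question lie in $F^{\rm ad}$, which is contained in some $M_{-n}$. It follows that a resolution of $Z_M$ has irregularity zero, whence the last assertion.
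\end{proof}

\begin{proposition}\label{deck}
If $\Gamma$ is finite, then $\Aut(M_{-\infty}/M_1)$ is trivial.
\end{proposition}

\begin{proof}
The groups $\cA_t=\Aut(M_{-\infty}/M_t)=\sigma^t\cA_0\sigma^{-t}$ increase with $t\in\Z$ and have trivial intersection. If they are nontrivial, all the inclusions are strict, so $[\cA_t:\cA_0]\ge2^t$. We fix $t\ge0$ and bound this index independently of $t$. Implied constants below do not depend on $t$.

\textbf{Step (i).} The compositum $E'$ of the finitely many fields $\tau(M)$, $\tau\in\cA_t$, lies in some $M_{-n}$. So does the compositum $E''$ of the fields $\sigma^jE'$, $j\ge0$. Let $E$ be the maximal unramified extension of $E''$. By Lemma~\ref{M}(3), applied to $M_{-n}$, we have $E\subset M_{-n'}$ for some $n'$. The field $E$ is invariant, and $\Cl(Z_E)$ is torsion-free.

The group $\cA_t$ preserves $\sigma^jE$ for every $j\ge0$, because $\sigma^{-j}\cA_t\sigma^j\subset\cA_t$. It acts on $Z_E$ through a finite group $H$ of order at least $[\cA_t:\cA_0]$. This group preserves the ramification divisor of each $g^j$. So, writing $R=R_g$, it preserves each $g^{j*}R$.

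\textbf{Step (ii).} Some component of $R$ is not totally invariant. Otherwise the infinite extension $M_{-\infty}=\bigcup_j\sigma^{-j}E$ of $M_{-n'}$ would contradict Lemma~\ref{M}(3). Thus $\kappa:=\kappa(Z_E)=|R|/(d-1)$ is positive, and (D1) applies to $R$.

Let $\chi\in\Z[T]$ be the characteristic polynomial of $g^*$ on $\Cl(Z_M)_\Q$. The group $\Cl(Z_E)$ embeds equivariantly in $\Cl(Z_{M_{-n'}})_\Q\cong\Cl(Z_M)_\Q$. So $\chi(g^*)R$ is the divisor of some $u\in E$. The functions $u_j=\sigma^ju$, $j\ge0$, are multiplicatively independent modulo $k^*$, and $H$ multiplies each of them by constants. Let $Y\subset\mathbb G_m^{2m}$ be the locus of $(u_0,\dots,u_{2m-1})$ over $k$. By (P) it has dimension $m$, and
\begin{equation}\label{order}
\#H\le[E:k(Y)]\cdot\#{\rm Stab}(Y).
\end{equation}

\textbf{Step (iii).} We bound $[E:k(Y)]\deg Y$. Apply Lemma~\ref{rational} to $V=Z_E$. Among the numbers $A=(2d)^i\cdot2m/\kappa$ with $0\le i<m$, there is one for which $0<\dim V_A(x)=\dim V_{2dA}(x)$. Then $V_A(x)=V_{dA}(x)$. Since $g$ multiplies degrees of curves by at most $d$, it preserves the fibration by these varieties. By (P), $V_A(x)=Z_E$. So $L^m\le A^m$, that is, $\kappa^mL^m=O(1)$.

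On a resolution of the map $(1:u_0:\dots:u_{2m-1})$, let $B$ be the pull-back of the hyperplane class. It is nef, and $B\cdot L^{m-1}=O(\kappa L^m)$ by the formula for the divisor of $u$. The Khovanskii--Teissier inequality \cite[\S1.6]{Laz} gives
\[
[E:k(Y)]\deg Y=B^m\le\frac{(B\cdot L^{m-1})^m}{(L^m)^{m-1}}=O(\kappa^mL^m)=O(1).
\]

\textbf{Step (iv).} We show that ${\rm Stab}(Y)$ is finite. For $s\ge m$, let $\ft_s$ be the space of $k$-derivations $\partial$ of $\overline F$ with $\partial u_j/u_j\in k$ for $0\le j\le s$. This is the Lie algebra of the stabilizer of the locus of $(u_0,\dots,u_s)$. So its field of constants has transcendence degree $m-\dim\ft_s$, and $\dim\ft_m<m$ by multiplicative independence. We have $\ft_{s+1}=\ft_s\cap\sigma\ft_s\sigma^{-1}$. If $\ft_{s+1}=\ft_s$, then $\sigma$ preserves the field of constants, and $\ft_s=0$ by (P). Hence $\ft_{2m-1}=0$.

Now B\'ezout's theorem gives $\#{\rm Stab}(Y)\le(\deg Y)^{2m}$, and $\#H=O(1)$ by \eqref{order}.
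\end{proof}

\section{The case of curves}\label{curves}

We keep the notation of Section~\ref{primitive} and assume that $\Gamma$ is finite. We also assume that $\Omega$ is an ultrapower of a field $\Omega_0\cong\C$ with respect to a nonprincipal ultrafilter on $\N$. An \emph{internal} variety is a sequence of varieties over $\Omega_0$, considered along this ultrafilter. Its numerical invariants are hyperreal numbers. The usual subvarieties of $\bP^N_\Omega$ are the internal ones of finite degree.

Let $C$ be an internal smooth projective curve with a nonconstant map to $Z_M$, and let $\delta=\deg_CL$. We assume that the image lies in no proper closed subset defined over $k$, and that the genus of $C$ is at most a finite multiple of $\delta$. Then $M$ embeds in the ultraproduct $\Omega(C)$ of the function fields. Choose $t\in M$ nonconstant on $C$, and put $\partial=d/dt$ and $M^+=M(\partial M)\subset\Omega(C)$. This field is finitely generated over $k$, say of transcendence degree $\mu$. By the bound on the genus, the degree on $C$ of each of its elements is at most a finite multiple of $\delta$.

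Here a \emph{divisor} means an $\mathbb R$-divisor on a smooth projective model over $k$ of a finite extension of $M^+$ in $\overline{\Omega(C)}$. Divisors are identified with their pull-backs. Intersection numbers and volumes are divided by the degree of the extension. Each model receives a map from an internal cover $C'\to C$ of finite degree, and we let $h(B)$ be the standard part of
\[
\frac{\deg_{C'}B}{\delta\,[C':C]}.
\]
The functional $h$ is linear, vanishes on principal divisors, and is nonnegative on effective ones. Fix an ample divisor $H$ on a model of $M^+$.

\begin{lemma}\label{variational}
Let $B_n=B_n'-B_n''$, where $B_n'$ and $B_n''$ are nef and $(B_n'+B_n'')\cdot H^{\mu-1}$ is bounded. If $\liminf B_n\cdot A^{\mu-1}\ge0$ for every ample divisor $A$ on every model, then $\liminf h(B_n)\ge0$.
\end{lemma}

\begin{proof}
Fix $\beta>0$, and put $h_\beta(B)=h(B)+\beta B\cdot H^{\mu-1}$. Let $\lambda\ge0$ be the infimum of $h_\beta(A)$ over ample $A$ with $A^\mu=1$. By Fujita approximation \cite[11.4.4]{Laz}, $h_\beta(B)\ge\lambda\vol(B)^{1/\mu}$ for every big $B$.

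For small $\theta>0$, choose such an $A$ with $h_\beta(A)\le\lambda+\theta^2$. Then $A\cdot H^{\mu-1}\le(\lambda+1)/\beta$. By the Khovanskii--Teissier inequality, all intersection numbers of $A$, $B_n'$ and $B_n''$ are bounded independently of $\theta$ and $n$. Siu's inequality \cite[2.2.15]{Laz}, applied to $(A+\theta B_n')-\theta B_n''$, gives for large $n$
\[
\vol(A+\theta B_n)\ge1+\mu\theta\,B_n\cdot A^{\mu-1}-O(\theta^2)\ge1-O(\theta^2).
\]
Hence $\lambda+\theta^2+\theta h_\beta(B_n)\ge\lambda-O(\theta^2)$, that is, $h_\beta(B_n)\ge-O(\theta)$. Let $\theta\to0$ and then $\beta\to0$.
\end{proof}

\begin{proposition}\label{bertini}
Let $E/M$ be finite, and put $E_n=\sigma^n(E)M$. Suppose that for all $n$ in a set $S\subset\N$ of positive upper density, $E_n$ embeds over $M$ in the function field of a cover $C_n\to C$ of finite degree whose number of branch points is infinitesimal relative to $\delta$. Then $E\subset M_{-\infty}$.
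\end{proposition}

\begin{proof}
\textbf{Step (i).} Suppose not, so that $E_n\ne M$ for all $n$. Let $\widehat E$ be the Galois closure of $E/M$. After replacing $E$ by some $E_n$, we may assume that the degrees of $E_n$ and of its Galois closure are constant. The Galois closure is then $\widehat E_n=\sigma^n(\widehat E)M$.

For every finitely generated extension $M'/M$, the fields $\widehat E_n$ and $M'$ are linearly disjoint over $M$ for large $n$. Otherwise some $M\subsetneq E'\subset\widehat E$ would satisfy $\sigma^n(E')M=\sigma^{n+b}(E')M$ for some $n\ge0$ and $b\ge1$, contrary to Lemma~\ref{M}(2).

Some $E_n$ is ramified over a free divisor. Otherwise, by (D2), the $E_n$ would eventually be unramified outside $\mathcal P$. There are only finitely many such extensions of a given degree, and we would again contradict Lemma~\ref{M}(2). So we may assume that $E/M$ is ramified along a prime divisor $D_1$ lying over a free divisor $D$ of $Z_M$. Let $w\in E$ be a uniformizer at $D_1$.

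\textbf{Step (ii).} Let $N_n$ be the standard part of $\delta^{-1}$ times the number of points of $C$ mapping to $g^{-n}(D)$. We claim that
\begin{equation}\label{few}
N_n=o(d^n)\qquad(n\in S,\ n\to\infty).
\end{equation}
For each point of $D$ there are $u,v\in M$, regular at that point and vanishing along $D$, whose divisors have no other common component. Finitely many such pairs suffice for all of $D$. So it is enough to count the common zeros on $C$ of $u_n=\sigma^nu$ and $v_n=\sigma^nv$, for one pair.

Put $w_n=\sigma^nw$, regarded as a function on $C_n$. Write $(y)_\infty$ for the polar divisor of $y$, on a model where $y$ is a morphism, and define
\[
\mathbf N_n=\min\big((\partial u_n/u_n)_\infty,(\partial v_n/v_n)_\infty\big),\qquad
\mathbf R_n=\min\big((\partial w_n)_\infty,(\partial(1/w_n))_\infty\big).
\]
The minima are taken valuation by valuation. They are differences of nef divisors, because $\max((y)_\infty,(y')_\infty)$ is the pull-back of a line by $(1:y:y')$. These nef divisors have $H$-degree $O(d^n)$. Indeed, $\sigma$ multiplies the height on $\overline M$ defined by $L$ by $d$. The height defined by $H$ is at most a constant multiple of this one. Differentiating a minimal polynomial of bounded degree shows that the height of $\partial y$ is $O(1+{\rm height}(y))$.

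A common zero of $u_n$ and $v_n$ which is not a pole of $dt$ contributes at least $1$ to $\deg_C\mathbf N_n$. At each point of $C_n$, one of $w_n$ and $1/w_n$ is regular, so $\mathbf R_n$ is bounded on $C_n$ by the divisor of zeros of $dt$. By the hypothesis on branch points, $h(\mathbf R_n)=O(1)$. Thus \eqref{few} will follow from Lemma~\ref{variational} applied to
\[
B_n=d^{-n}\big([E:M]\,\mathbf R_n-\mathbf N_n\big),\qquad n\in S.
\]

To check its hypothesis, let $A$ be nef on a model $Y$ dominating $Z_M$, and push $B_n$ forward to $Y$ from a model of $k(Y)E_n$. On a dense open set $Y^\circ$, the map to $Z_M$ is smooth and $\partial$ takes regular functions on $Z_M$ to regular functions on $Y$. Extend $\partial|_M$ to a rational vector field on $Y$. Along each of the finitely many divisors outside $Y^\circ$, all logarithmic derivatives have poles of bounded order. So the coefficients of the push-forward along these divisors are at least $-O(d^{-n})$.

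Now let $\Xi$ be a prime divisor meeting $Y^\circ$ along which $\mathbf N_n$ is nonzero. Then $\Xi$ maps onto a component of the reduced divisor $g^{n*}D$, and $\mathbf N_n$ has order $1$ along $\Xi$. If $y\in M$ is a uniformizer at $D$, then $\partial\sigma^ny$ is a unit at $\Xi$. For large $n$, Step (i) gives $k(Y)E_n=k(Y)\otimes_{\sigma^nM}\sigma^nE$. So this field has a valuation lying over both $\Xi$ and $\sigma^nD_1$. Since $w^2$ divides $y$ at $D_1$, the function $\partial w_n$ has a pole at this valuation; otherwise $\partial\sigma^ny$ would vanish there. Then $\partial(1/w_n)$ has a pole as well. Hence the push-forward of $B_n$ has a nonnegative coefficient along $\Xi$. It follows that $B_n\cdot A^{\mu-1}\ge-O(d^{-n})$, which proves \eqref{few}.

\textbf{Step (iii).} Let $\rho$ be the rank of $\Cl(Z_M)$. By Szemer\'edi's theorem there is $b\ge1$ such that, for infinitely many $n$,
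\begin{equation}\label{AP}
n+bi\in S\qquad(0\le i\le\rho+2m).
\end{equation}
By (D1), some nonzero combination of the divisors $g^{bi*}D$, $0\le i\le\rho$, is the divisor of a function $y\in M$. The functions $y,\sigma^by,\dots,\sigma^{mb}y$ are multiplicatively independent modulo $k^*$, but algebraically dependent. Take a linear relation among their monomials with no vanishing proper subsum, and let $y'\in M\setminus k$ be the ratio of two of its terms.

Write $h(y)$ for $h((y)_\infty)$. By the theorem of Brownawell and Masser \cite{BM}, in a vanishing sum of $l$ functions on a curve of genus $\gamma$, with no vanishing proper subsum and with $s$ zeros and poles in all, the ratios have degree at most $\binom l2(s+2\gamma)$. Applying $\sigma^n$ to our relation and restricting to $C$, we get
\[
h(\sigma^ny')=O\Big(1+\sum_{i=0}^{\rho+m}N_{n+bi}\Big)\qquad\text{for all } n.
\]
By (P), each $x\in M$ is algebraic over $k(y',\dots,\sigma^{(m-1)b}y')$. Consequently $h(\sigma^nx)=O(\sum_{i<m}h(\sigma^{n+bi}y'))$, which by \eqref{few} is $o(d^n)$ for $n$ as in \eqref{AP}. But if $x$ runs over affine coordinates on $Z$, then $\sum_xh(\sigma^nx)\ge h(g^{n*}L)=d^n$. This is a contradiction.
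\end{proof}

\begin{theorem}\label{birational}
Assume that $Z$ is primitive and $\Gamma$ is finite. Let $V\subset Z$ be an internal subvariety of positive dimension which lies in no proper closed subset defined over $k$, and put $V_j=\Phi^j(V)$. If $\kappa(V_j)$ is infinitesimal for all $j\in\N$, then the set of $n\in\N$ for which $V_n\to V_{n+1}$ is not birational has density zero.
\end{theorem}

\begin{proof}
Suppose that this set $S$ has positive upper density. Let $C$ be a very general intersection of $\dim V-1$ hyperplanes in the normalization of $V$. By adjunction, its genus is $O(\deg_CL)$. This remains true after we pass to a cover of finite degree which maps to $Z_M$. We identify $z$ with the tautological point of $Z$ over $\Omega(C)$.

Fix $s\ge0$, and let $n\in S$ with $n\ge s$. The fiber product $V\times_{V_{n+1}}V_{n-s}$ has a component, dominating $V$, on which the two maps to $V_n$ differ. By \eqref{RH}, the branch divisor $B$ of this component over $V$ has $|B|$ infinitesimal. Restricting to $C$ gives a cover $C_n\to C$ with few branch points, as in Proposition~\ref{bertini}. Its function field contains, through some embedding over $M$, the coordinates of $\sigma^ny$ for a point $y\in(\sigma^{-s}Z)(\overline F)$ with
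\[
\Phi^{s+1}(y)=\Phi(z),\qquad\Phi^s(y)\ne z.
\]
There are finitely many such $y$, so one of them occurs for a set of $n$ of positive upper density. By Proposition~\ref{bertini}, this $y$ is defined over $M_{-\infty}$.

The point $y$ is a Galois conjugate of $\sigma^{-s}z$ over $\sigma F$, hence also over $M_1$, by Lemma~\ref{M}(1). So the finite set of $M_1$-embeddings $M_{-s}\to M_{-\infty}$ which move $z$ is nonempty for every $s$. An element of the inverse limit of these sets is a nontrivial automorphism of the algebraic extension $M_{-\infty}/M_1$. This contradicts Proposition~\ref{deck}.
\end{proof}

\section{Proof of our main results}\label{proofs}

We first prove the existence of recurrent points. Skew-periodic subvarieties are included because the induction passes to generic fibers.

\begin{theorem}\label{recurrent}
Let $N$, $d$ and $q$ be as in Theorem~\ref{local}. There is a constant $Q=Q(N,d,q)$ with the following property. Let $K$ and $\Phi$ be as in that theorem. Let $\ell_0\subset\Qpb$ be the algebraic closure of the field generated by the coefficients of $\Phi$, and let $\ell_1\supset\ell_0$ be countable. Let $V\subset\bP^N_K$ be skew-periodic relative to $\ell_0$, and recurrent. Then $V$ has a recurrent point which is generic over $\ell_1$ and is defined over a finite extension of $K$ whose residue field has at most $Q$ elements.
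\end{theorem}

\begin{proof}
We use induction on $r=\dim V$, for all $q$ at once; the case $r=0$ is trivial. We may always replace $V$ by $\Phi^j(V)$. Indeed, if $x'\in\Phi^j(V)$ is as required, then $x=\lim_{l\to\fu}\Phi^{l-j}(x')$ is recurrent, lies on $\eps(V)=V$, and satisfies $\Phi^j(x)=x'$.

Suppose that the theorem fails in dimension $r$. Choose a counterexample for each $Q=i\in\N$, and form their ultraproduct. We call the $i$-th factor the $i$-th \emph{level}, and we suppress $i$ from the notation. Statements about levels are meant for almost all levels, and \emph{bounded} means bounded independently of the level. To reach a contradiction, we shall find the required point over an extension of bounded residue degree.

Let $\Omega$ be the ultrapower of $\Qpb$, and let $k_0\subset\Omega$ be the algebraic closure of the field generated by the coefficients of $\Phi$. A variety over $k_0$ is represented at each level by a variety which is defined over $\ell_0$ and over an extension of $K$ of bounded degree. At each level, put $\ell=\overline{\ell_0(V)}$; we may assume that $\ell\subset\ell_1$.

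\textbf{Step (i).} \emph{A variety of bounded degree containing $V$.} There are a hyperinteger $n$, divisible by every positive integer, and an internal automorphism $\tau$ of $\Omega$, fixing $\ell_0$ at each level, such that $\Phi^n(V)=\tau V$. For each hyperinteger $j\ge0$, let $X_j$ be the smallest closed subset of $\bP^N_\Omega$ containing the internal variety $\Phi^j(V)$. It is irreducible, $X_{j+1}=\Phi(X_j)$, and $X_{j+n}=\tau X_j$.

Give the hyperintegers modulo $n$ their uniform Loeb measure, which is invariant under the shift. The locus of $X_j$ over $k_0$ is a measurable function of $j$ with countably many values. By Poincar\'e recurrence, $X_j$ is skew-periodic for almost every $j$. Among such indices choose one minimizing $(\dim X_j,\dim\cC_{X_j})$ lexicographically, rename it $0$, and put $X=X_0$.

Choose $W\subsetneq X$ of maximal dimension such that $W$ contains a generic point of $X$ and $(X,W)$ is skew-periodic; a generic point of $X$ is a candidate. Replace $\Phi$ by an iterate, keeping $\eps$ unchanged, so that $\Phi(X,W)$ is conjugate to $(X,W)$. For every hyperinteger $j$, the variety $\Phi^j(X)$ is the support of a cycle in the family $\cC_X$, and it contains $X_j$. By minimality, for almost every $j$ this cycle equals $X_j$ and is conjugate to $X$.

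The only effective cycle with the dimension and degree of $X$ which contains $V$ is $X$ itself. So at each level $X$ is defined over $K$ and over $\ell$, and $\eps(X)=X$.

\textbf{Step (ii).} \emph{A primitive quotient.} Let $w\in\cC_W$ correspond to $W$, and let $Z\subset\cC_W$ be its locus over $\overline{k_0(X)}$. Then $X=\bigcup_{y\in Z}W_y$. By Lemma~\ref{chow}(2), a generic point of $X$ lies on only finitely many of these cycles. So $\dim Z=\dim X-\dim W>0$. Moreover $Z$ is primitive. For if $W'\subset Z$ violated primitivity, then $\bigcup_{y\in W'}W_y$, which has dimension $\dim W+\dim W'$, would contradict the maximality of $W$.

Let $\cI$ be the locus over $k_0$ of $(\xi,X,w,Z)$, where $\xi\in W$ is generic over $k_0(X)$. It is invariant, and it is generically finite over the locus of $(\xi,X)$. Choose a generic point $x\in V$ at each level, and choose $\tau$ so that also $\Phi^n(x)=\tau x$. In the ultraproduct, $x$ is a generic point of $X$. The map $\tau^{-1}\Phi^n$ sends the finite fiber of $\cI$ over $(x,X)$ to itself. After replacing $n$ by a multiple, it has a fixed point there. Replacing $Z$ by a conjugate, we write this point as $(x,X,z,Z)$. Thus
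\[
\Phi^n(V,x,X,z,Z)=\tau(V,x,X,z,Z).
\]

Denote images under $\Phi^j$ by a subscript $j$. By Step (i), $(x_j,X_j,z_j,Z_j)$ is a generic point of $\cI$ for almost every $j$. We shift the index once more, so that this holds for all $j\in\Z$. We then choose $\sigma\in\Aut(\Omega/k_0)$ with $\sigma(Z_j,z_j)=(Z_{j+1},z_{j+1})$ for all $j\in\Z$. Section~\ref{primitive} now applies to $Z$. The resulting group $\Gamma$ is the same for almost every choice of the starting index.

At each level, Lemma~\ref{padic}(2) gives a recurrent point $x^*\in X$, generic over $\ell_1$ and of bounded degree over $K$. Choose $z^*\in Z$ with $x^*\in W_{z^*}$. It too has bounded degree, and $x^*\in W_{\eps(z^*)}$. Therefore
\begin{equation}\label{zstar}
z^*\text{ and }\eps(z^*)\text{ have transcendence degree at least }\dim Z\text{ over }\ell_1.
\end{equation}

\textbf{Step (iii).} \emph{Reduction to the choice of a fiber.} At each level, let $Y\subset Z$ be the locus of $z$ over $\ell$, and put $r'=\dim Y$. We have $r'\ge1$, for otherwise $V\subset W_z\subsetneq X$. Let $U\subset V$ be the locus of $x$ over $\overline{\ell(z)}$. It has dimension $r-r'$, and $\Phi^n(U)=\tau U$. Let $Y'$ be the locus of $(z,U)$ over $\ell$; it is generically finite over $Y$. The locus of $(x,z)$ over $\ell$ is one of boundedly many components lying over $V$ in the incidence correspondence between $X$ and $Z$. So, after an extension of bounded degree, $Y$ and $Y'$ are defined over $K$.

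It suffices to find, at each level, a point $(z',U')\in Y'$ such that:
\begin{itemize}
\item[(a)] $\eps(z')$ has transcendence degree at least $r'$ over $\ell_1$;
\item[(b)] some forward image of $U'$ is defined over an extension of $K$ of bounded residue degree.
\end{itemize}
Indeed, $(V,\eps(z'),\eps(U'))$ lies in the locus of $(V,z,U)$ over $\ell_0$, because this locus is closed and invariant under $\Phi^n$. By (a), it is a generic point of that locus. So $\eps(U')$ is an irreducible, skew-periodic, recurrent subvariety of $V$ of dimension $r-r'$. By (b) and the induction hypothesis, it has a recurrent point $x'$ of bounded residue degree which is generic over $\ell_1(\eps(z'))$. Since $z$ is algebraic over $\ell(x)$, the point $\eps(z')$ is algebraic over $\ell(x')$. Hence $x'$ has transcendence degree $r$ over $\ell_1$, as required.

\textbf{Step (iv).} \emph{The case where $\Gamma$ is finite.} We first show that $Y=Z$. Suppose not. For each hyperinteger $j$, choose a real number $A$ maximizing $\dim(Y_j)_A(z_j)$, and put $W'_j=(Y_j)_A(z_j)$. By Lemma~\ref{rational}(2), this is a subvariety of finite degree which does not depend on $A$. We have $\Phi(W'_j)\subset W'_{j+1}$ and $W'_{j+n}=\tau W'_j$. Poincar\'e recurrence, applied to the locus of $(Z_j,W'_j)$ over $k_0$, shows that this pair is skew-periodic for almost every $j$. As $z_j\in W'_j\subset Y_j\ne Z_j$, primitivity forces $W'_j$ to be a point. Now $\kappa(Y_j)\ge0$ by \eqref{RH}, so Lemma~\ref{rational}(1) shows that $\kappa(Y_j)$ is infinitesimal for almost every $j$.

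The degrees of the maps $Y_j\to Y_{j+1}$ are bounded, and their product over $n$ consecutive indices is $d^{r'n}$. So they exceed $1$ on a set of positive measure. By the ergodic theorem, a set of starting indices of positive measure visits this set with positive density. This contradicts Theorem~\ref{birational}. Hence $Y=Z$.

At each level, the fields $\ell(z_j,U_l)$ decrease with $l$ and are finite over $\ell(z_j)$. Let $E_j$ be their eventual value. Then $E_j=E_{j+1}(z_j)$ and $E_{j+n}=\tau E_j$. The degrees $[E_j:\ell(z_j)]$ are nondecreasing and periodic, hence constant. Let $T_j$ be the normalization of $Z_j$ in the Galois closure of $E_j$. Then $T_j$ is the normalized pull-back of $T_{j+1}$, and $T_{j+n}=\tau T_j$. So $\kappa(T_j)\ge0$ by \eqref{RH}. The reduced branch divisor $B_j$ of $T_j$ over $Z_j$ therefore satisfies $|B_j|\le2\kappa(Z)$ for all $j\in\Z$.

In particular $B_0$ has finite degree, so it is a divisor over $\Omega$. The argument for (D3), applied to the covers $T_{-j}$, shows that the ramification index of $T_0$ over each prime divisor $D$ divides $\nu(D)$. (Divisors not defined over $k$ count as free, with $\nu=1$.) The representatives of $(Z_F,\nu)$ at the various levels are general members of an algebraic family, so they have the same topological type as $(Z_F,\nu)$. Hence $[E_0:\ell(z)]\le\#\Gamma$ at each level.

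Take $z'=z^*$, which is generic in $Y=Z$, and any $(z',U')\in Y'$ above it. Then (a) holds by \eqref{zstar}. For large $l$, the varieties $\Phi^l(U')$ obtained from the various choices of $U'$ form a set with at most $\#\Gamma$ elements, which is Galois stable over $K(z^*)$. So (b) holds.

\textbf{Step (v).} \emph{The case where $\Gamma$ is infinite: lifting the iterates.} By Proposition~\ref{group}, there is a Galois cover $G\to Z_F$, where $G$ is $\bP^1$ or an abelian variety over $k_0$. Let $c\in\cC$ be the parameter used there, corresponding to $Z_{-n_0}$. Spread the cover out to a family of finite maps $\eta_t:G\to\cC_W$, where $t$ runs over a connected finite \'etale cover $\pi:\cC'\to\cC^\circ$. At each level, whenever $\pi(t')=\Phi^j(\pi(t))$, there is a morphism $\alpha:G\to G$ with
\begin{equation}\label{lift}
\Phi^j\circ\eta_t=\eta_{t'}\circ\alpha,
\end{equation}
and $\alpha^{-1}\{0,\infty\}=\{0,\infty\}$ if $G=\bP^1$. Indeed, for $j=1$ and generic $t$ this holds because the cover is canonically attached to $(Z_F,\nu)$ and is invariant. This case passes to each level. It gives all $j$ by composition, and then all $t$ by specialization, since a rational lift through a finite morphism is regular on a normal variety.

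The numerical class $\lambda$ of $\eta_t^*L$ does not depend on $t$, and $\alpha^*\lambda=d^j\lambda$. If $G=\bP^1$, then $\alpha(u)=\beta u^{\pm d^j}$ for a constant $\beta$. If $G$ is abelian, then $\alpha$ is a translate of an isogeny whose degree is prime to $p$ and whose eigenvalues all have absolute value $d^{j/2}$.

The locus of $(X,c)$ over $k_0$ is invariant and generically finite over $\cC_X$. As $\eps(X)=X$, it contains $(X,\eps(c))$. So $\eps(c)$ lies in $\cC^\circ$ and is algebraic over $k_0(X)$. From now on we work at one level. Fix $t_0$ over $c$. For each $j$ with $\Phi^j(c)\in\cC^\circ$, choose $t_j$ over $\Phi^j(c)$, and $\alpha_j$ as in \eqref{lift} for $(t_0,t_j)$. There are boundedly many choices, so all of them are defined over one finite extension of $\Q_p$. Taking limits along $\fu$, we get
\begin{equation}\label{limit}
\eps(\eta_{t_0}(a))=\eta_{t_\infty}(\alpha_\infty(a))\qquad(a\in G),
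\end{equation}
where $t_\infty=\lim t_j$ is defined over $\ell$ and $\alpha_\infty(a)=\lim\alpha_j(a)$.

Take a component of $Y'\times_ZG$ dominating $Y'$, and let $T$ be the normal variety birational to it which is finite over $G$. After an extension of bounded degree, $T$ is defined over $K$. The Galois group of $G\to Z_F$ permutes the possible components transitively, so $\Phi^n$ induces a finite map $T\to\tau T$ multiplying $\lambda$ by $d^n$.

If $G=\bP^1$, the Riemann--Hurwitz formula for this map shows that $T$ has genus $0$ and exactly two points over $\{0,\infty\}$. So $T\to G$ has the form $y\mapsto\beta y^e$ with $\beta\in K^*$.

If $G$ is abelian, we use $\kappa(T)\ge0$. It shows that the nonzero pull-backs to $T$ of invariant $r'$-forms have no zeros on the smooth locus, so they are proportional. Hence the image of $T$ has constant Gauss map and is a translate of an abelian subvariety. By purity, $T$ is \'etale over this image. So $T$ is a torsor under an abelian variety which is isogenous to a subvariety of $G$.

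\textbf{Step (vi).} \emph{If $G$ is abelian, it has potentially good reduction.} We use Berkovich spaces over $\C_p$. For $j$ a multiple of $n$, let $S_j\subset X_j^{\rm an}$ be the finite nonempty set of points reducing to generic points of the reduction of $X_j$. As the reduction of $\Phi$ is finite, the preimage of $S_j$ in $X^{\rm an}$ is $S_0$. Let $S_j'\subset Z_j^{\rm an}$ be the image of $S_j$ under the incidence correspondence. It is finite and nonempty, because the points of $S_j$ lie over the generic point of $X_j$. Since $\Phi^j$ maps each $W_y$ onto $W_{\Phi^j(y)}$, the preimage of $S'_j$ in $Z^{\rm an}$ is contained in $S'_0$. Thus the finite set $\eta_{t_0}^{-1}(S'_0)$ contains a fiber of $\alpha_j$ for every such $j$.

Let $\rho$ be the toric rank of $G$ over $\C_p$. By Raynaud's uniformization, $G^{\rm an}$ retracts functorially onto a real torus of dimension $\rho$ \cite[\S6.5]{Berk}, and a fiber of $\alpha_j$ maps onto a fiber of the induced affine map. That map has degree $d^{j\rho/2}$, by the size of the eigenvalues. So $\rho=0$, as claimed.

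\textbf{Step (vii).} \emph{Conclusion when $\Gamma$ is infinite.} We claim that there are a finite totally ramified extension $K'/K$ and a nonempty open set $O\subset T(K')$ on which the composite of $T\to G$ with $\alpha_\infty$ is an analytic immersion.

Let $G$ be abelian. The fixed field of a lift of Frobenius in ${\rm Gal}(\overline K/K)$ is totally ramified, and its maximal unramified extension is $\overline K$. So we may choose $K'$ such that, over an unramified extension of $K'$, the torsor $T$ has a point and its structure group has good reduction. An unramified torsor under an abelian variety with good reduction is trivial \cite[I.3.8]{Milne}, so $T(K')\ne\emptyset$. The linear parts of the $\alpha_j$ lie in the compact group $({\rm End}(G)\otimes\Z_p)^\times$. Hence, in logarithmic coordinates, $\alpha_\infty$ is locally an invertible affine map. The claim follows.

Let $G=\bP^1$, and choose $u^*$ with $\eta_{t_0}(u^*)=z^*$. By \eqref{zstar} and \eqref{limit}, neither $u^*$ nor $\alpha_\infty(u^*)$ is $0$ or $\infty$. Choose $K'$ and $y\in K'$ such that $u=\beta y^e$ has the same absolute value as $u^*$. Then $\alpha_\infty(u)\ne0,\infty$. For $v$ near $1$ we have $\alpha_\infty(uv)=\alpha_\infty(u)v^\theta$, where $\theta=\lim\pm d^j\in\Z_p^\times$. The claim follows again.

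The map $\eta_{t_\infty}$ is finite. So, for each subvariety of $\cC_W$ of dimension less than $r'$, the points of $O$ sent into it by \eqref{limit} form a closed nowhere dense set. There are countably many such subvarieties over $\overline{\ell_1}$. By Baire's theorem, some point of $O$ avoids all these sets and the indeterminacy locus of $T\dashrightarrow Y'$. Its image $(z',U')\in Y'(K')$ satisfies (a) and (b). This completes the proof of Theorem~\ref{recurrent}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
Let $Y$ have period $n$. By Theorem~\ref{recurrent}, it has a generic recurrent point $x$ over a field whose residue field has at most $Q$ elements. By Lemma~\ref{padic}(1), there is $b$, depending only on $N$ and $Q$, with $\Phi^{bp^e}(x)\to x$. Being generic, $x$ lies on no other variety of the cycle of $Y$, and the same is true of all points near $x$. So $\Phi^{bp^e}(Y)=Y$ for large $e$, and $n$ divides $bp^e$.
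\end{proof}

\begin{proof}[Proof of Theorem~\ref{global}]
Among the first $s+d+2$ primes there are two, $p$ and $p'$, which do not divide $d$ and do not lie below a prime of bad reduction. The residue fields of $K$ above them have bounded size. By Theorem~\ref{local}, the period divides both $bp^e$ and $b'p'^{e'}$, with $b$ and $b'$ bounded in terms of $N$, $d$, $D$ and $s$. So it divides $bb'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{polarized}]
By \cite[Corollary~2.2]{Fak2}, there is an embedding $X\subset\bP^N_K$ for which $\Phi$ extends to an endomorphism of $\bP^N_K$. By Cassels' theorem \cite{Cassels}, for infinitely many $p$ there is an embedding $K\to\Q_p$ under which its nonzero coefficients and its resultant are units. Applying Theorem~\ref{local} at two such primes not dividing the degree gives (1).

By \cite{BGT3}, the set in (2) is a union of finitely many infinite arithmetic progressions and a set of Banach density zero. Fix one of these progressions. The Zariski closures of the tails of the corresponding part of the orbit stabilize at a closed set $V'\subset V$. Its geometric components are periodic. Each has a dense set of $K$-points, so each is defined over $K$. By (1), $\Phi^b(V')=V'$. Hence every sufficiently large member of the progression begins a progression of common difference $b$ inside the set in (2).
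\end{proof}

\end{document}
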